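\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=35mm,bottom=35mm,left=30mm,right=30mm]{geometry}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\cA{\mathcal{A}}
\def\fa{\mathfrak{a}}
\def\fo{\mathfrak{o}}
\newcommand\Res{\operatorname{Res}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\Nm{\mathrm{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $Q_1,Q_2$ be non-proportional irreducible binary quadratic forms whose product has no fixed prime divisor. We prove that for infinitely many $x\in\Z^2$ one has
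\[Q_1(x)=m_1p_1,\qquad Q_2(x)=m_2p_2,\qquad |m_1|,|m_2|\leqslant(\log|x|)^{C},\]
where $p_1,p_2$ are primes and $C$ is an absolute constant. With slightly larger cofactors, $p_1$ and $p_2$ can be taken from arbitrary dense sets of split primes. We also prove the conjecture of Harpaz and Wittenberg for two quadratic points over $\Q$.
\end{abstract}

\title{Pairs of binary quadratic forms and dense sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

For $x=(x_1,x_2)$ we write $|x|=\max(|x_1|,|x_2|)$. Throughout, $Q_1$ and $Q_2$ are integral binary quadratic forms which are irreducible over $\Q$ and are not proportional. Schinzel's hypothesis predicts that $|Q_1(x)|$ and $|Q_2(x)|$ are simultaneously prime infinitely often, unless $Q_1Q_2$ has a fixed prime divisor. This is open. Systems of linear forms were settled by Green, Tao and Ziegler \cite{GT,GTZ}. For one quadratic form together with linear forms, see Fouvry and Iwaniec \cite{FI}, Green and Sawhney \cite{GS}, and Achenjang and Woo \cite{AW}. For two quadratic forms, Marasingha \cite{Mar} showed by a sieve that, under certain conditions on the forms, $Q_1Q_2$ infinitely often has at most five prime factors.

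The problem is also an extreme case of the study of quadratic equations in primes. Green \cite{Green} counted the prime solutions of generic quadratic equations in eight variables, and seven variables are treated in \cite{Seven}. Pei, Tan, Zhang and Zhao \cite{PTZZ} adapted Green's method to solve translation invariant equations in eight variables in dense sets of primes. In three variables the solutions are parametrized by binary quadratic forms. Thus asking for just two prime coordinates already leads to the problem above.

We prove the prediction up to factors of polylogarithmic size.

\begin{theorem}\label{Main}
There is an absolute constant $j_0$ with the following property. Suppose that $Q_1Q_2$ has no fixed prime divisor, and let $j\geqslant j_0$. Then there are infinitely many primitive $x\in\Z^2$ such that
\[|Q_1(x)|=p_1q_0,\qquad |Q_2(x)|=p_2q_1\cdots q_j,\]
where $p_1,p_2,q_0,\dots,q_j$ are primes and $\max(q_0,\,q_1\cdots q_j)\leqslant(\log|x|)^{j}$.
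\end{theorem}

In particular the number of prime factors of each value is prescribed exactly, so the theorem goes beyond the parity barrier of sieve theory. We are not aware of an earlier published result of this kind, even with cofactors as large as $|x|^{\varepsilon}$.

All the primes in Theorem \ref{Main} can be required to be norms from given number fields. This has the following consequence. Let $a_1,a_2$ be non-conjugate quadratic irrationals and $K_i=\Q(a_i)$. Let $b_i\in K_i^\times$, and let $L_i/K_i$ be arbitrary finite extensions. Denote by $V$ the variety over $\Q$ given by
\begin{equation}\label{defV}
b_i(x_1-a_ix_2)=\Nm_{L_i/K_i}(z_i),\qquad z_i\ \text{invertible}\qquad(i=1,2).
\end{equation}

\begin{theorem}\label{norms}
The variety $V$ satisfies the Hasse principle and weak approximation.
\end{theorem}

\begin{theorem}\label{HWthm}
Let $S$ be a finite set of places of $\Q$ which contains $\infty$ and the primes above which some $b_i$ is not a unit or some $L_i/K_i$ ramifies. For $v\in S$ let $t_v\in\Q_v$ be such that $b_i(t_v-a_i)$ is a norm from $(L_i\otimes\Q_v)^\times$ for $i=1,2$. Then there is $t_0\in\Q$, arbitrarily close to each $t_v$, with the following property. If $w$ is a finite place of $K_i$ not above $S$ and $w(t_0-a_i)>0$, then $L_i$ has a place of degree one over $w$.
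\end{theorem}

Theorem \ref{HWthm} is Conjecture 9.1 of Harpaz and Wittenberg \cite{HW} for two quadratic points over $\Q$. The conjecture was known, among other cases, for points of total degree at most two and for rational points over $\Q$. One may consult \cite{HWW} for its history, and \cite{BHB} for norm equations with one quadratic polynomial. By \cite[Theorem 9.17]{HW} (see also \cite[Section 1]{HWW}), Theorem \ref{HWthm} applies to any smooth proper rationally connected fibration over $\mathbb P^1_\Q$ whose non-split fibres lie over two quadratic points and whose smooth fibres satisfy the Hasse principle and weak approximation. It shows that the rational points are dense in the Brauer--Manin set, whatever the splitting fields of the two fibres may be.

Next we state our result for dense sets. No equidistribution is assumed of the sets.

\begin{theorem}\label{dense}
There is an absolute constant $C$ with the following property. Let $N$ be large in terms of $Q_1,Q_2$, and let $\delta\geqslant\exp(-(\log N)^{1/C})$. For $i=1,2$ let $\cA_i$ be a set of at least $\delta N$ primes up to $N$, modulo each of which $Q_i$ has a nontrivial zero. Then there are a primitive $x\in\Z^2$ and $p_i\in\cA_i$ such that
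\[Q_i(x)=m_ip_i,\qquad m_i\in\Z,\qquad |m_i|\leqslant\exp\big((\log(1/\delta))^{C}\big)\qquad(i=1,2).\]
\end{theorem}

For example, take the forms $x_1^2\pm2x_1x_2-x_2^2$, and let $\cA$ contain a proportion $(\log N)^{-O(1)}$ of the primes $p\equiv\pm1\pmod 8$ up to $N$. Then the translation invariant equation $u^2+v^2=2w^2$ has a nontrivial solution with $u=m_1p_1$, $v=m_2p_2$, $p_i\in\cA$ and $|m_i|\leqslant\exp((\log\log N)^{O(1)})$. Our method does not control the third coordinate, and it does not remove the cofactors.

All these results come from one Type II estimate with arbitrary coefficients. To state it we need some notation. If $Q_i=ax_1^2+bx_1x_2+dx_2^2$, put $\omega_i=\big(\begin{smallmatrix}0&-d\\a&b\end{smallmatrix}\big)$. Then $K_i=\Q[\omega_i]$ is a quadratic field of matrices. We set $\cO_i=K_i\cap\Mat_2(\Z)$. One checks that
\begin{equation}\label{basic}
Q_i(\alpha\xi)=\det(\alpha)\,Q_i(\xi)\quad(\alpha\in K_i),\qquad \det(\xi,\omega_i\xi)=Q_i(\xi).
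\end{equation}
The resultant $\Res(Q_1,Q_2)$ is nonzero. We write $\|\alpha\|$ for the largest absolute value of an entry of $\alpha$, and we say that $\alpha$ \emph{divides} $\xi$ if $\xi\in\alpha\Z^2$.

\begin{definition}
A \emph{family of scale $U$} in $\cO_i$ is a set of at least $U/\log^2U$ elements $\pi\in\cO_i$ with $\|\pi\|\leqslant2\sqrt U$, whose determinants are distinct primes in $[U/2,2U]$.
\end{definition}

Let $\cV$ be the set of primitive vectors in $\Z^2$, and let $\cR(X)=\{\xi:X/2<|\xi|\leqslant X\}$. Functions on $\Z^2$ are extended by zero to $\Q^2$. We define
\[\|g\|_\square=\sup_{\cC,\,q,\,a}\Big|\sum_{\xi\in\cC,\ \xi\equiv a\ (\mathrm{mod}\ q)}g(\xi)\Big|,\]
where $\cC\subset\R^2$ is convex, $q\geqslant1$ and $a\in\Z^2$.

\begin{proposition}[Type II estimate]\label{typeII}
There is an absolute constant $c>0$ with the following property. Let $y$ be large in terms of $Q_1,Q_2$, let $j$ be an integer, and suppose that
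\begin{equation}\label{param}
6\leqslant j\leqslant y^c,\qquad P=y^{j/3},\qquad y^2\leqslant\log X\leqslant P^c.
\end{equation}
Let $\cT$ be a family of scale $P$ in $\cO_1$, let $\Pi$ be a family of scale $y$ in $\cO_2$, and let $\cS$ be the set of products of $j$ distinct elements of $\Pi$. Let $g,h,\alpha_\pi,\beta_\rho$ be bounded by $1$ in absolute value. If $g$ is supported on $\cR(X)$ and $\|g\|_\square\leqslant X^2e^{-y^2}$, then
\begin{equation}\label{eqtypeII}
\sum_{\pi\in\cT}\sum_{\rho\in\cS}\alpha_\pi\beta_\rho\sum_{\xi\in\cV}g(\pi^{-1}\xi)\,h(\rho^{-1}\xi)\ll|\cS||\cT|X^2P^{-3-c}.
\end{equation}
\end{proposition}

The inner sum has about $X^2P^{-3}$ terms. So we save a power of $P$, although $P$ may be only a power of $\log X$.

The study of correlations through high moments of a divisibility graph is due to Helfgott and Radziwi\l\l\ \cite{HR}, following Tao \cite{Tao}. Pilatte \cite{Pil} used products of several primes in such graphs. For consecutive integers and shifted primes these ideas have recently been taken much further; see \cite{OAI,Walsh}. Our graph is of a different kind, since its edges come from two non-commuting subgroups of $\GL_2(\Q)$. We follow a walk which alternately multiplies and divides by elements of $\cT$ and $\cS$. We force the primes of $\Pi$ to cancel along the walk, so that they supply randomness without increasing the height of the product. The product is then almost uniformly spread over all rational matrices of its height, and the average over those matrices is controlled by $\|g\|_\square$.

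\section{Proofs of Theorems \ref{Main}, \ref{norms} and \ref{HWthm}}

In this section we assume Proposition \ref{typeII}. We use Kai's refinement of Mitsui's prime number theorem.

\begin{lemma}[Section 3.1 of \cite{Kai}]\label{kai}
Let $L$ be a number field of degree $n$ and $\fa$ a nonzero fractional ideal. There are $c',\kappa>0$ with the following property. Let $\cC\subset L\otimes\R$ be an open convex set in the ball of radius $U$ about $0$. Let $1\leqslant q\leqslant\exp(c'\sqrt{\log U})$, and let $\alpha$ generate $\fa/q\fa$. Then
\[\sum_{\substack{\lambda\in\cC,\ \lambda\equiv\alpha\ (\mathrm{mod}\ q\fa)\\ \lambda\fa^{-1}\ \mathrm{prime}}}\log\Nm(\lambda\fa^{-1})=\frac{\kappa}{|(\fo_L/q)^\times|}\int_\cC\big(1+O(|\Nm x|^{\beta-1})\big)dx+O\big(U^ne^{-c'\sqrt{\log U}}\big).\]
Here $\beta<1$ is the exceptional real zero of a real Hecke character modulo $q$, and the term containing $\beta$ is omitted if there is no such zero.
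\end{lemma}

Write $\cL=\log Z$. Call $Z$ \emph{good} if neither $L_1$ nor $L_2$ has an exceptional zero $\beta>1-\cL^{-1/2}$ to a modulus $q\leqslant\exp(2\cL^{1/4})$.

\begin{lemma}\label{good}
There are arbitrarily large good $Z$.
\end{lemma}
\begin{proof}
Suppose that $Z$ is large and not good. Then $\beta$ is a zero of the zeta function of a field $F$ of bounded degree with $\log|\operatorname{disc}F|\ll\cL^{1/4}$. By \cite[Lemma 8]{Stark}, a real zero within $(4\,[F:\Q]!\log|\operatorname{disc}F|)^{-1}$ of $1$ comes from a quadratic subfield. Hence $L(\beta,\chi)=0$ for a real primitive Dirichlet character $\chi$ of some conductor $q_\chi$, and
\[(\log q_\chi)^3<\cL<(1-\beta)^{-2}.\]
By Page's theorem \cite[Chapter 14]{Dav}, a large $\cL$ lies in at most one of these intervals as $(\chi,\beta)$ varies. A half-line cannot be covered by disjoint bounded open intervals.
\end{proof}

Let $Q_i$ be an integral quadratic form with $Q_i(a_i,1)=0$. Put $\ell_i(x)=b_i(x_1-a_ix_2)$ and $d_i=[L_i:K_i]$. The linear form $\ell_i$ is a left eigenvector of $\omega_i$. We may therefore identify $\Q[\omega_i]$ with $\Q(a_i)$ so that $\ell_i(\alpha\xi)=\alpha\ell_i(\xi)$.

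Call a finite set of primes $\Sigma$ \emph{large} if every $p\notin\Sigma$ has the following properties.
\begin{itemize}
\item One has $p\geqslant5$ and $p\nmid\Res(Q_1,Q_2)$, and $p$ is unramified in $L_1$ and $L_2$.
\item The numbers $b_i$ and $Q_i/\Nm_{K_i/\Q}(\ell_i)$ are units at $p$, and $\ell_i(\Z_p^2)=\fo_{K_i}\otimes\Z_p$.
\end{itemize}
These conditions exclude only finitely many primes.

\begin{proposition}\label{points}
Let $\Sigma$ be large and let $j\geqslant 240/c$. For $v\in\Sigma\cup\{\infty\}$ let $(\xi_v,z_{1,v},z_{2,v})\in V(\Q_v)$, and suppose that $\xi_p$ is a primitive vector of $\Z_p^2$ for $p\in\Sigma$. Fix neighbourhoods of these local points. Then for every sufficiently large good $Z$ there is $(\xi,z_1,z_2)\in V(\Q)$ with $\xi\in\cV$ such that the following hold.

(i) The point lies in the given neighbourhood for each $p\in\Sigma$, and $(\xi/Z,z_1/Z^{1/d_1},z_2/Z^{1/d_2})$ lies in the given neighbourhood at $\infty$.

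(ii) Away from $\Sigma$, the ideal $(z_1)$ is a product of prime ideals of prime norms $p_1,q_0$, and $(z_2)$ is a product of prime ideals of prime norms $p_2,q_1,\dots,q_j$. Moreover $q_0\leqslant2\cL^{j/60}$ and $q_1,\dots,q_j\leqslant2\cL^{1/20}$.
\end{proposition}

\begin{proof}
Implied constants may depend on everything except $Z$. Put
\[y=\cL^{1/20},\qquad P=y^{j/3},\qquad Z_1=ZP^{-1/2},\qquad Z_2=ZP^{-3/2},\qquad X=\tfrac43|\xi_\infty|Z_1.\]
Then $P^c\geqslant\cL^4$ and \eqref{param} holds. Let $W$ be a high power of $\prod_{p\in\Sigma}p$; in particular $W\fo_{K_i}\subset\cO_i$. Let $w_i\geqslant0$ be a smooth function on $L_i\otimes\R$ which is positive at $z_{i,\infty}$ and is supported in a small neighbourhood of it.

\emph{The families.} Apply Lemma \ref{kai} to $L_i$ with the fixed modulus $W$. For large $U$ we obtain $\gg U/\log U$ integers $\lambda\equiv1\pmod W$ of distinct prime norms, with $\lambda/U^{1/(2d_i)}$ in any prescribed neighbourhood of $1$. Their norms to $K_i$ form a family of scale $U$ in $\cO_i$. We choose $\cT$ and $\Pi$ in this way, using a neighbourhood of $1$ which is small in terms of $w_1,w_2$ and $j$.

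\emph{The weights.} Let $\fa_i$ be the fractional ideal of $L_i$ which is generated by $z_{i,p}$ at $p\in\Sigma$ and is trivial elsewhere. Define
\[g_i(\eta)=\sum_\lambda w_i(\lambda/Z_i^{1/d_i})\log\Nm(\lambda\fa_i^{-1}).\]
The sum is over $\lambda\in L_i$ such that $\Nm_{L_i/K_i}\lambda=\ell_i(\eta)$, the ideal $\lambda\fa_i^{-1}$ is a prime ideal of prime norm, and $\lambda\in z_{i,p}(1+W\fo_{L_i}\otimes\Z_p)$ for all $p\in\Sigma$.

Let $\mathcal U_i\subset\prod_{p\in\Sigma}\Z_p^2$ be the image of the product of these cosets under $\ell_i^{-1}\circ\Nm_{L_i/K_i}$. It is a compact open neighbourhood of $(\xi_p)$ consisting of primitive vectors. The function $g_i$ is supported on $\Z^2$. An ideal has $O(1)$ generators in the relevant region, so $g_i\ll\cL$.

Let $\nu_i$ be the product probability measure on $\widehat\Z^2$ which is uniform on $\mathcal U_i$, and is uniform on $\{\eta:Q_i(\eta)\in\Z_p^\times\}$ for $p\notin\Sigma$. We claim that for convex $\cC$ and $q\leqslant\exp(\cL^{1/4})$,
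\begin{equation}\label{equi}
\sum_{\eta\in\cC,\ \eta\equiv a\ (\mathrm{mod}\ q)}g_i(\eta)=\nu_i(a+q\widehat\Z^2)\int_\cC\phi_i(x/Z_i)\,dx+O\big(Z_i^2e^{-\cL^{1/3}}\big).
\end{equation}
Here $\phi_i\geqslant0$ is a fixed smooth function, positive at $\xi_\infty$ and supported near it.

Indeed, the class of $\lambda$ modulo $qW\fa_i$ determines $\eta$ modulo $q$. The norm is a homomorphism, and it is surjective on units at unramified primes. So it carries the uniform measure on the classes of $\lambda$ to $\nu_i$. At $\infty$ the norm is a submersion, so it carries $w_i$ to a smooth density. Cut the support of $w_i$ into cubes of side $\exp(-\cL^{2/5})$. The cubes whose images meet the boundary of $\cC/Z_i$ have total volume $O(\exp(-\cL^{2/5}))$. Now apply Lemma \ref{kai} to each dilated cube and each class. The exceptional term is negligible because $Z$ is good, and prime ideals of composite norm contribute $O(Z_i\cL)$. This proves \eqref{equi}.

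\emph{A model for $g_1$.} Let $Y=e^{2y^2}$, and let $\varrho(p)\leqslant2/p$ be the density of the zeros of $Q_1$ modulo $p$. Put
\[\tilde g(\eta)=\phi_1(\eta/Z_1)\,\frac{1_{\mathcal U_1}(\eta)}{\operatorname{meas}\mathcal U_1}\prod_{p<Y,\ p\notin\Sigma}\frac{1_{p\nmid Q_1(\eta)}}{1-\varrho(p)}\ll\cL.\]
By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} with level $Z^{1/10}$, the formula \eqref{equi} also holds with $\tilde g$ in place of $g_1$ when $q<Y$. A class to a modulus $q\geqslant Y$ has $O(X^2/Y^2)$ points in $\cR(X)$. Hence $\|g_1-\tilde g\|_\square\ll X^2/Y$. Both functions are supported on $\cR(X)$, so Proposition \ref{typeII} gives
\begin{equation}\label{replace}
\sum_{\pi\in\cT}\sum_{\rho\in\cS}\sum_{\xi\in\cV}(g_1-\tilde g)(\pi^{-1}\xi)\,g_2(\rho^{-1}\xi)\ll|\cS||\cT|X^2P^{-3}\cL^{-2}.
\end{equation}

\emph{The main term.} We claim that for all $\pi\in\cT$ and $\rho\in\cS$,
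\begin{equation}\label{lower}
\sum_{\xi\in\cV}\tilde g(\pi^{-1}\xi)\,g_2(\rho^{-1}\xi)\gg X^2P^{-3}\cL^{-1}.
\end{equation}
Write $\xi=\rho\zeta$ with $g_2(\zeta)\neq0$. The set $\mathcal U_2$ is invariant under $\rho$, and $Q_2(\xi)$ is squarefree away from $\Sigma$. So $\xi$ is automatically primitive. We restrict $\zeta/Z_2$ to a small fixed ball about $\xi_\infty$, on which $\phi_2(\zeta/Z_2)\gg1$ and $\phi_1(\pi^{-1}\xi/Z_1)\gg1$. The remaining conditions imposed by $\tilde g$ have the following probabilities when $\zeta$ has law $\nu_2$.
\begin{itemize}
\item At $\Sigma$ we need $\xi\in\pi\mathcal U_1=\mathcal U_1$. This has probability $\gg1$, since $\mathcal U_1\cap\mathcal U_2$ is open and nonempty.
\item At $p=\det\pi$ we need $\xi=\pi\eta$ with $Q_1(\eta)\in\Z_p^\times$, which is a condition modulo $p^2$. Every such $\xi$ is a primitive zero of $Q_1$ modulo $p$, so $Q_2(\xi)$ is a unit. The probability is therefore $\gg1/P$.
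\item At $p\mid\det\rho$ we have $p\mid Q_2(\xi)$, so $p\nmid Q_1(\xi)$ holds automatically.
\item At any other $p<Y$ we need $p\nmid Q_1(\xi)$. This fails with probability at most $2/(p-1)\leqslant1/2$.
\end{itemize}
We sift by the last set of primes, using \eqref{equi} for $g_2$ and the fundamental lemma with level $Y^s$, where $s$ is a large constant. All moduli are $\exp(O(\cL^{1/10}))$, so the remainder terms are negligible. We obtain the lower bound $\gg Z_2^2P^{-1}(\log Y)^{-2}$, which gives \eqref{lower}.

By \eqref{replace} and \eqref{lower}, there are $\pi,\rho$ and $\xi\in\cV$ with $g_1(\pi^{-1}\xi)g_2(\rho^{-1}\xi)>0$. Let $z_1$ be the product of an element $\lambda$ counted by $g_1(\pi^{-1}\xi)$ and the chosen element of $L_1$ with norm $\pi$. Define $z_2$ in the same way from $g_2(\rho^{-1}\xi)$ and the $j$ factors of $\rho$. Then $\ell_i(\xi)=\Nm_{L_i/K_i}(z_i)$, and (i) and (ii) hold by construction.
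\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} assuming Proposition \ref{typeII}]
Let $a_i$ be a root of $Q_i(t,1)$, and take $b_i=1$ and $L_i=K_i$. Choose a large $\Sigma$, any $\xi_\infty$ with $Q_1Q_2(\xi_\infty)\neq0$, and $\xi_p\in\Z_p^2$ with $Q_1Q_2(\xi_p)\in\Z_p^\times$ for $p\in\Sigma$. With small enough neighbourhoods, the point $\xi$ given by Proposition \ref{points} has $Q_1Q_2(\xi)$ prime to $\Sigma$ and $|\xi|\asymp Z$. The theorem follows from (ii) and Lemma \ref{good}.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{norms} and \ref{HWthm} assuming Proposition \ref{typeII}]
Given local points at $\Sigma\cup\{\infty\}$, there is a positive rational $\Sigma$-unit $u$ such that $\xi_p/u$ is primitive for all $p\in\Sigma$. Replacing $(x,b_i)$ by $(x/u,ub_i)$ keeps $\Sigma$ large. So the primitivity assumption in Proposition \ref{points} costs nothing.

For Theorem \ref{norms}, suppose that $V$ is everywhere locally soluble. Enlarge the set of places at which we wish to approximate to $\Sigma\cup\{\infty\}$ with $\Sigma$ large, and apply Proposition \ref{points}. Choose $r\in\Q$ close to $1$ at each $p\in\Sigma$, with $rZ^{1/(d_1d_2)}$ close to $1$ in $\R$. Then $(r^{d_1d_2}\xi,r^{d_2}z_1,r^{d_1}z_2)$ is the required rational point.

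For Theorem \ref{HWthm}, enlarge $S$ to $\Sigma\cup\{\infty\}$ with $\Sigma$ large. At each new prime put $t_p=p^{-m}$, where $m$ is a large multiple of $d_1d_2$. Then $b_i(t_p-a_i)$ is a unit times $p^{-m}$, so it is a local norm. Moreover $w(t-a_i)<0$ for $w\mid p$ and $t$ close to $t_p$. Apply Proposition \ref{points} with $\xi_v=(t_v,1)/u$. Write $\xi=(x_1,x_2)$ for the resulting vector and put $t_0=x_1/x_2$. If $w$ is not above $\Sigma$ and $w(t_0-a_i)>0$, then $w(\ell_i(\xi))>0$. So $w$ lies below a prime factor of $z_i$, and this factor has degree one by (ii).
\end{proof}

\section{Reduction to a single scale}

In Sections 3--7 we keep the notation of Proposition \ref{typeII}. Let $\theta=10^{-4}$. Let $\varepsilon>0$ be small in terms of $\theta$, and let $c$ be small in terms of $\varepsilon$. Implied constants in exponents are absolute, and $o(1)$ refers to $y\to\infty$. By \eqref{param},
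\begin{equation}\label{sizes}
\begin{gathered}
P^{1-c}\leqslant|\cT|\leqslant P,\qquad |\cS|\geqslant(|\Pi|/j)^j\geqslant P^{3-6c},\qquad 100^j\leqslant P^c,\\
P=X^{o(1)},\qquad \prod_{\varpi\in\Pi}\det\varpi\leqslant16^y=X^{o(1)}.
\end{gathered}
\end{equation}
For $\pi\in\cT$ and $\rho\in\cS$ we have
\begin{equation}\label{normsizes}
\|\pi^{\pm1}\|\leqslant4P^{\pm1/2},\qquad\|\rho^{\pm1}\|\leqslant8^jP^{\pm3/2}.
\end{equation}
Since $P\geqslant y^2$, no determinant occurs in both $\cT$ and $\Pi$.

Let $E$ be the set of primitive vectors which are divisible by at most $j\log y=3\log P$ elements of $\Pi$. We use two divisor bounds.
\begin{itemize}
\item[(D1)] A vector in $E$ has at most $(e\log y)^j\leqslant P^c$ divisors in $\cS$.
\item[(D2)] A vector with $0<|\xi|\leqslant X^2$ has at most $\log X\leqslant P^c$ divisors in $\cT$, because their determinants divide $Q_1(\xi)\neq0$.
\end{itemize}
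Define
\[\Phi g(\zeta)=(|\cS||\cT|)^{-1/2}\sum_{\rho\in\cS}\sum_{\pi\in\cT}\alpha_\pi\beta_\rho\,1_E(\rho\zeta)\,g(\pi^{-1}\rho\zeta).\]
The heart of the paper is the following estimate, which asks for a power saving in $\|g\|_\square$.

\begin{proposition}\label{single}
Suppose that \eqref{param} holds and that $g$ is supported on $\cR(X)$, with $\|g\|_2\leqslant X$ and $\|g\|_\square\leqslant X^{2-10\theta}$. Then $\|\Phi g\|_2\leqslant P^{-\varepsilon/20}X$.
\end{proposition}

In this section we deduce Proposition \ref{typeII} from it. We move the structured part of $g$ to a smaller scale, in the spirit of the sampling principle of Magyar, Stein and Wainger \cite{MSW}.

\begin{lemma}\label{descent}
Assume Proposition \ref{single}. Suppose that \eqref{param} holds, that $g$ is supported on $\cR(X)$, and that $\|g\|_2\leqslant X$. Put $X'=\sqrt X$. Then there is $g'$ supported on $\cR(X')$ such that $\|g'\|_2\leqslant2X'$ and
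\[\frac{\|g'\|_\square}{X'^2}\leqslant\frac{\|g\|_\square}{X^2}+O(X^{-1/200}),\qquad\frac{\|\Phi g\|_2}{X}\leqslant\frac{\|\Phi g'\|_2}{X'}+O(P^{-\varepsilon/20}).\]
\end{lemma}
\begin{proof}
Let $R\asymp X^{1/100}$ be an even integer. Partition $\cR(1)\subset\R^2$ into $3R^2$ squares $B$ of side $1/R$. Let $\psi$ run over the elements of $(\Q/\Z)^2$ of order at most $R$; there are at most $R^3$ of them. For $U\in\{X,X'\}$ put
\[G_U(\xi)=\sum_{B,\psi}c(B,\psi)1_{UB}(\xi)e(\psi\cdot\xi),\qquad c(B,\psi)=\frac{R^2}{X^2}\sum_{\xi\in XB}g(\xi)e(-\psi\cdot\xi)\ll R.\]
Distinct frequencies are $R^{-2}$-separated. So the Gram matrix of the functions $(R/U)1_{UB}(\xi)e(\psi\cdot\xi)$ differs from the identity by $O(R^3/U)$ in each entry, and by $O(R^6/U)=o(1)$ in operator norm. It follows that $\|G_U\|_2\leqslant2U$.

We claim that for every convex $\cC$ and every class $a$ modulo $q$,
\begin{equation}\label{same}
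U^{-2}\sum_{\xi\in U\cC,\ \xi\equiv a}G_U(\xi)=X^{-2}\sum_{\xi\in X\cC,\ \xi\equiv a}g(\xi)+O(R^{-1/2}).
\end{equation}
If $q>R$, both normalized sums are $O(1/R)$ by Cauchy's inequality. If $q\leqslant R$ and $\cC$ is one of the squares $B$, we expand the congruence in additive characters and obtain \eqref{same} with error $O(R^5/U)$. For general $\cC$ we sum this over the squares inside $\cC$. The $O(R)$ squares meeting the boundary contribute $O(R^{-1/2})$ by Cauchy's inequality. This proves \eqref{same}.

Put $g'=G_{X'}$. The bound for $\|g'\|_\square$ follows from \eqref{same}. Also by \eqref{same}, Proposition \ref{single} applies to $(g-G_X)/3$. So $\|\Phi(g-G_X)\|_2\leqslant3P^{-\varepsilon/20}X$.

It remains to compare $\Phi G_X$ and $\Phi G_{X'}$. The condition $\rho\zeta\in E$ says that $\zeta$ is primitive and satisfies a congruence condition modulo $\prod\det\varpi$. Thus $\|\Phi G_U\|_2^2$ expands into $R^{10}X^{o(1)}$ terms, with coefficients $O(R^2)$, of the form
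\[\sum_{\zeta\in\cV\cap U\cC}f(\zeta).\]
Here $\cC\subset[-1,1]^2$ is convex, $|f|\leqslant1$, and $f$ has period $m\leqslant R^2X^{o(1)}$. None of these data depends on $U$. By M\"obius inversion such a sum equals $\kappa U^2+O(mU\log U)$, with $\kappa$ independent of $U$. Hence the two values of $U^{-2}\|\Phi G_U\|_2^2$ differ by $O(R^{14}X^{-1/2+o(1)})=O(X^{-1/3})$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeII} assuming Proposition \ref{single}]
Put $X_0=X$ and $g_0=g/2$. As long as $\log X_s\geqslant2y^2$, apply Lemma \ref{descent} and put $X_{s+1}=\sqrt{X_s}$ and $g_{s+1}=g_s'/2$. The process stops at an index $r$ with $y^2\leqslant\log X_r<2y^2$ and $2^r\leqslant\log X\leqslant P^c$. At that point
\[X_r^{-2}\|g_r\|_\square\ll e^{-y^2}+X_r^{-1/100}\ll X_r^{-1/100}.\]
So Proposition \ref{single} applies to $g_r$, and we obtain $\|\Phi g\|_2\ll P^{c-\varepsilon/20}X$.

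By \eqref{normsizes}, $\Phi g$ is supported on $|\zeta|\leqslant XP^{-1+c}$. By Cauchy's inequality and \eqref{sizes}, the terms of \eqref{eqtypeII} with $\xi\in E$ contribute
\[(|\cS||\cT|)^{1/2}\sum_\zeta h(\zeta)\Phi g(\zeta)\ll|\cS||\cT|X^2P^{-3+6c-\varepsilon/20}.\]
This is acceptable. The other primitive $\xi$ have $|\xi|\ll X\sqrt P$ and are divisible by $m=\lfloor3\log P\rfloor+1$ elements of $\Pi$. Since $\sum_{\varpi\in\Pi}1/\det\varpi\leqslant1$, there are $\ll X^2P/m!\ll X^2P^{-4}$ such vectors. Each contributes at most $|\cS||\cT|$.
\end{proof}

\section{Interpretation by walks}

We now start the proof of Proposition \ref{single}. The function $\Phi g$ depends only on the values of $g$ on $\cV$. By M\"obius inversion, the divisor bound and Cauchy's inequality,
\[\|g1_\cV\|_\square\leqslant X^{7\theta}\|g\|_\square+\sum_{m>X^{7\theta}}\sum_{\xi\in m\Z^2}|g(\xi)|\ll X^{2-3\theta}.\]
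So from now on we assume only that
\begin{equation}\label{gprim}
g\ \text{is supported on}\ \cV\cap\cR(X),\qquad\|g\|_2\leqslant X,\qquad\|g\|_\square\ll X^{2-3\theta}.
\end{equation}
Let $k$ be the largest integer with $P^k\leqslant X^{2-\theta}$. Then $P^k=X^{2-\theta+o(1)}$ and $k\leqslant P^c$. We write $A\lessapprox B$ for $|A|\leqslant X^{O(c)}B$. In particular $P^{O(ck)}\lessapprox1$.

\begin{definition}
A \emph{word} is a sequence $w=(\pi_t,\rho_t,\sigma_t,\tau_t)_{1\leqslant t\leqslant k}$ with $\pi_t,\tau_t\in\cT$ and $\rho_t,\sigma_t\in\cS$. Its \emph{product} is
\[\gamma(w)=(\tau_k^{-1}\sigma_k\rho_k^{-1}\pi_k)\cdots(\tau_1^{-1}\sigma_1\rho_1^{-1}\pi_1).\]
For $0\leqslant s\leqslant4k$, let $\gamma_s$ be the product of the $s$ rightmost factors. We call $w$ a \emph{walk from $\xi$} if $\gamma_s\xi\in\cV$ for all $s$ and $\gamma_s\xi\in E$ for odd $s$. We call $w$ \emph{alternating} if, for each $\varpi\in\Pi$, the terms of $\rho_1,\sigma_1,\rho_2,\sigma_2,\dots$ having $\varpi$ as a factor are alternately $\rho$'s and $\sigma$'s.
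\end{definition}

By \eqref{normsizes} we have $\|\gamma_s\|\lessapprox1$. So (D2) applies to all vectors on a walk from a point of $\cR(X)$.

A high moment of $\Phi$ would involve all words. The next lemma restricts to alternating words at the small cost of a factor $2^j$.

\begin{lemma}\label{moment}
There are coefficients $|c(w)|\leqslant1$, vanishing unless $w$ is alternating, such that $(2^{-j}\|\Phi g\|_2)^{2k}\leqslant X^{2k-2}\mathcal M$, where
\[\mathcal M=(|\cS||\cT|)^{-k}\sum_wc(w)\sum_{\xi:\ w\ \text{is a walk from}\ \xi}g(\xi)\,\overline{g(\gamma(w)\xi)}.\]
\end{lemma}
\begin{proof}
Identify $\rho\in\cS$ with its set of factors. Let $\Omega$ be the set of subsets of $\Pi$, with the uniform probability measure. On $L^2(\Z^2\times\Omega)$ define the bounded operator
\[\Psi f(\zeta,A)=(|\cS||\cT|)^{-1/2}\sum_{\rho\in\cS,\ \rho\subset A}\ \sum_{\pi\in\cT}\alpha_\pi\beta_\rho\,1_E(\rho\zeta)\,f(\pi^{-1}\rho\zeta,A\setminus\rho).\]
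Take $f(\xi,A)=g(\xi)$. The mean of $\Psi f(\zeta,A)$ over $A$ is $2^{-j}\Phi g(\zeta)$, so $\|\Psi f\|\geqslant2^{-j}\|\Phi g\|_2$. The spectral theorem and Jensen's inequality give
\[\|\Psi f\|^{2k}\leqslant\|f\|^{2k-2}\langle(\Psi^*\Psi)^kf,f\rangle.\]
Expanding the inner product gives $\mathcal M$. The coefficient $c(w)$ is $\prod_t\alpha_{\pi_t}\beta_{\rho_t}\overline{\beta_{\sigma_t}\alpha_{\tau_t}}$ times a probability. It is the probability that, starting from a random $A$, one can add $\rho_1$, remove $\sigma_1$, add $\rho_2$, and so on, always adding absent elements and removing present ones. This is possible only if $w$ is alternating.
\end{proof}

Along an alternating walk the denominators at the primes of $\Pi$ do not accumulate. It is here that we need the forms to be binary.

\begin{lemma}\label{confine}
Let $w$ be an alternating walk from $\xi$, and let $p=\det\varpi$ with $\varpi\in\Pi$. Then $p\gamma_s\in\Mat_2(\Z_p)$ for all $s$.
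\end{lemma}
\begin{proof}
The vector $\xi$ is primitive in each lattice $\Lambda_s=\gamma_s^{-1}\Z_p^2$. At a factor $\rho_t^{-1}$ with $\varpi\in\rho_t$, the lattice is replaced by a sublattice of index $p$. At a factor $\sigma_t$ with $\varpi\in\sigma_t$, it is replaced by an overlattice of index $p$. At all other factors it is unchanged.

A lattice of rank two in which $\xi$ is primitive has exactly one sublattice of index $p$ containing $\xi$. So an enlargement followed by a reduction returns to the previous lattice. Since the two kinds of change alternate, there is a lattice $\Lambda^-$ which has index $1$ or $p$ in every $\Lambda_s$. Hence $p\Z_p^2=p\Lambda_0\subset\Lambda^-\subset\Lambda_s$.
\end{proof}

\section{The contribution from words with many repetitions}

A word has $2k$ positions occupied by letters from $\cT$. Let $J(w)$ be the set of those positions whose letter occurs more than once in $w$.

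\begin{lemma}\label{fresh}
Let $\zeta\in\cV$ and $\tau\in\cT$. Then $\tau$ divides $\sigma\zeta$ for at most $P^{2+c}$ elements $\sigma\in\cS$.
\end{lemma}
\begin{proof}
Let $p=\det\tau$. The set $\{\sigma\in\cO_2:\sigma\zeta\in\tau\Z^2\}$ is a subgroup containing $p\cO_2$. If it were all of $\cO_2$, then $\zeta$ and $\omega_2\zeta$ would lie in $\tau\Z^2$. By \eqref{basic}, $p$ would then divide both $Q_1(\zeta)$ and $Q_2(\zeta)$. This is impossible, since $p\nmid\Res(Q_1,Q_2)$. So the set consists of at most $p$ classes modulo $p\cO_2$. By \eqref{normsizes}, each class contains $O(64^jP)$ elements of $\cS$.
\end{proof}

\begin{lemma}[Many repetitions]\label{repeat}
The words with $|J(w)|>\varepsilon k$ contribute $\lessapprox X^{2-\varepsilon/2}$ to $\mathcal M$.
\end{lemma}
\begin{proof}
Call one of the $2k$ positions \emph{old} if its letter has occurred earlier in the word. The words in question have at least $\varepsilon k/2$ old positions. Fix the set of old positions, which can be done in at most $4^k$ ways. Fix also the starting point $\xi\in\cR(X)$. We count the walks by choosing the letters in order.
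\begin{itemize}
\item There are $|\cT|$ choices for $\pi_t$, or at most $2k$ if its position is old.
\item There are at most $P^c$ choices for $\rho_t$, by (D1).
\item There are at most $|\cS|P^c$ choices for $(\sigma_t,\tau_t)$, by (D2). If the position of $\tau_t$ is old, there are at most $2kP^{2+c}$ choices, by Lemma \ref{fresh}.
\end{itemize}
By \eqref{sizes}, each old position saves a factor $P^{1-O(c)}$. So the number of these walks from $\xi$ is
\[\lessapprox(|\cS||\cT|)^kP^{-\varepsilon k/2}\leqslant(|\cS||\cT|)^kX^{-\varepsilon/2}.\]
The reverse of a walk is a walk, so the same bound holds when the endpoint is fixed in $\cR(X)$. The lemma follows from $2|g(\xi)g(\xi')|\leqslant|g(\xi)|^2+|g(\xi')|^2$.
\end{proof}

\section{Counting words with the same product}

Fix a set $J$ of at most $\varepsilon k$ of the $2k$ positions, and fix the letters at these positions. The other letters from $\cT$ will be called \emph{free}. Let $M$ be the product of $\prod_{\varpi\in\Pi}\det\varpi$ and the determinants of the fixed letters, counted with multiplicity. Then $M\leqslant X^{O(\varepsilon)}$. Fix also a class $\xi_0$ modulo $M^2$. There are $X^{O(\varepsilon)}$ ways to make all these choices.

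Call a word $w$ \emph{admissible} if it is alternating, has $J(w)=J$, has the given letters at $J$, and is a walk from at least one $\xi\equiv\xi_0\pmod{M^2}$.

Let $w$ be admissible. For every $p\mid M$ we have $M\gamma_s\in\Mat_2(\Z_p)$. This is Lemma \ref{confine} for the primes of $\Pi$, and it is clear for the others. Consequently
\begin{equation}\label{residue}
\gamma_s\xi\ \text{modulo}\ p\ \text{is the same for all}\ \xi\equiv\xi_0\pmod{M^2}\qquad(p\mid M).
\end{equation}
If $p\nmid M$, then at most one letter of $w$ lies outside $\GL_2(\Z_p)$. So each $\gamma_s\xi$ is the image of $\xi$ or of $\gamma(w)\xi$ under an element of $\GL_2(\Z_p)$. It follows that, for $\xi\equiv\xi_0\pmod{M^2}$, the word $w$ is a walk from $\xi$ if and only if $\xi\in\cV$ and $\gamma(w)\xi\in\cV$.

By \eqref{gprim}, the part of $\mathcal M$ corresponding to our choices is therefore
\begin{equation}\label{piece}
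\sum_{\gamma\in\mathcal G}\mu(\gamma)F(\gamma).
\end{equation}
Here $\mathcal G$ is the set of products of admissible words, and
\[\mu(\gamma)=(|\cS||\cT|)^{-k}\sum_{\substack{w\ \text{admissible}\\ \gamma(w)=\gamma}}c(w),\qquad F(\gamma)=\sum_{\xi\equiv\xi_0\ (\mathrm{mod}\ M^2)}g(\xi)\,\overline{g(\gamma\xi)}.\]

\begin{lemma}\label{distinct}
If $\sigma,\sigma'\in\cS$ and the forms $Q_1\circ\sigma$ and $Q_1\circ\sigma'$ are proportional, then $\sigma=\sigma'$.
\end{lemma}
\begin{proof}
The matrix $u=\sigma'\sigma^{-1}$ permutes the two complex lines on which $Q_1$ vanishes. Since $u\in K_2$, it fixes the two lines on which $Q_2$ vanishes. So $u^2$ has four eigenlines and is scalar. Thus $\sigma'^2$ is a rational multiple of $\sigma^2$.

Let $\varpi\in\Pi$ and $p=\det\varpi$. If $p$ divided the trace of $\varpi$, it would ramify in $K_2$, which is impossible for large $y$. Hence $\varpi^2\not\equiv0\pmod p$. It follows that each of $\sigma^2$ and $\sigma'^2$ has coprime entries. So $\sigma'^2=\pm\sigma^2$ and $\det\sigma=\det\sigma'$. An element of $\cS$ is determined by its determinant.
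\end{proof}

\begin{lemma}\label{flat}
We have $\sum_{\gamma\in\mathcal G}|\mu(\gamma)|^2\lessapprox P^{-2k}$.
\end{lemma}
\begin{proof}
The determinant of $\gamma(w)$ determines the set of free $\pi_t$ and the set of free $\tau_t$. So a given $\gamma$ arises from at most $k!^2\lessapprox1$ sequences $(\pi_t,\tau_t)_t$. By Cauchy's inequality,
\[\sum_\gamma|\mu(\gamma)|^2\lessapprox(|\cS||\cT|)^{-2k}\mathcal N.\]
Here $\mathcal N$ counts pairs of admissible words $w=(\pi_t,\rho_t,\sigma_t,\tau_t)_t$ and $w'=(\pi_t,\rho'_t,\sigma'_t,\tau_t)_t$ with $\gamma(w)=\gamma(w')$. It suffices to show that $\mathcal N\lessapprox|\cS|^{2k}$.

We first choose $\pi_1$. Then, for $t=1,\dots,k$ in turn, we choose
\[\rho_t,\ \rho_t',\ \sigma_t,\ \sigma_t',\ \tau_t,\ \pi_{t+1},\]
omitting the last letter when $t=k$. By \eqref{residue} and (D1), there are at most $P^c$ choices for each of $\rho_t$ and $\rho_t'$. After choosing $\sigma_t$ and $\sigma_t'$ we know the partial products $G=\gamma_{4t-1}$ and $G'=\gamma'_{4t-1}$ of the two words. Put
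\[\kappa=G'G^{-1},\qquad r_t=\Res(Q_1,Q_1\circ\kappa).\]
The numerator of the rational number $r_t$ is at most $P^{O(k)}$ in absolute value.

\medskip
\noindent\textbf{Claim.} If $\tau_t$ or $\pi_{t+1}$ is free, then its determinant $p$ divides the numerator of $r_t$.

Suppose that $\tau=\tau_t$ is free. Write $\gamma(w)=H\tau^{-1}G$ and $\gamma(w')=H'\tau^{-1}G'$. The matrices $G,G',H,H'$ all lie in $\GL_2(\Z_p)$. The equality of the two products gives
\[\tau^{-1}\kappa\tau=H'^{-1}H\in\GL_2(\Z_p).\]
So $\kappa$ preserves the lattice $\tau\Z_p^2$. This lattice contains a primitive vector $v$, and \eqref{basic} gives $Q_1(v)\equiv Q_1(\kappa v)\equiv0\pmod p$. Hence $p\mid r_t$.

If $\pi_{t+1}$ is free, we commute it past $\tau_t^{-1}$ and write $\pi_{t+1}=p\tau^{-1}$, where now $\tau\in\cO_1$ is its adjugate. The same argument applies. This proves the claim.
\medskip

If $r_t\neq0$, the claim leaves $O(k^2)$ choices for $(\tau_t,\pi_{t+1})$, since letters which are not free are already fixed. If $r_t=0$, then $Q_1\circ\kappa$ is proportional to $Q_1$, because $Q_1$ is irreducible. Given the earlier choices, Lemma \ref{distinct} shows that this happens for at most one $\sigma_t'$. So the number of choices at stage $t$ is
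\[\ll P^{2c}\big(k^2|\cS|^2+|\cS||\cT|^2\big)\ll P^{4c}|\cS|^2,\]
where we used $|\cT|^2\leqslant|\cS|$. Taking the product over $t$ completes the proof.
\end{proof}

\section{Proof of Proposition \ref{single}}

It remains to bound the mean square of $F(\gamma)$. For this we forget how $\gamma$ was constructed.

\begin{lemma}\label{meansquare}
We have $\sum_{\gamma\in\mathcal G}|F(\gamma)|^2\leqslant X^{8-3\theta+O(\varepsilon)}$.
\end{lemma}
\begin{proof}
Choose $1\leqslant B\lessapprox1$ such that $\|\gamma\|\leqslant B$ for all $\gamma\in\mathcal G$. Put $\Lambda_\gamma=\Z^2\cap\gamma^{-1}\Z^2$. The index of this lattice is the product of the determinants of the free $\tau_t$ and a divisor of $M^2$. So the index is $X^{2-\theta+O(\varepsilon)}$.

Fix one such lattice $\Lambda$, of index $d$. Let $\mathcal H$ be the set of all rational matrices $\gamma$ with $\gamma\Lambda\subset\Z^2$ and $\|\gamma\|\leqslant B$. If $\Lambda_\gamma=\Lambda$, the sum defining $F(\gamma)$ may be restricted to $\xi\in\Lambda$. We make this restriction, extend the sum over $\gamma$ to $\mathcal H$, and open the square. This gives
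\begin{equation}\label{open}
\sum_{\gamma\in\mathcal G,\ \Lambda_\gamma=\Lambda}|F(\gamma)|^2\leqslant\sum_{\xi,\xi'\in\Lambda}|g(\xi)g(\xi')|\,|\mathcal K(\xi,\xi')|,\qquad\mathcal K(\xi,\xi')=\sum_{\gamma\in\mathcal H}\overline{g(\gamma\xi)}\,g(\gamma\xi').
\end{equation}

Let $\xi,\xi'\in\Lambda\cap\cV\cap\cR(X)$. Extend $\xi$ to a basis $\xi,\zeta$ of $\Lambda$, and write $\xi'=a\xi+m\zeta$. The map $\gamma\mapsto(u,v)=(\gamma\xi,\gamma\zeta)$ identifies the matrices satisfying $\gamma\Lambda\subset\Z^2$ with $\Z^2\times\Z^2$. For fixed $u$, the condition $\|\gamma\|\leqslant B$ says that $v$ lies in a convex set.

If $\xi'\neq\pm\xi$, then $m\neq0$. For fixed $u$, the vector $\gamma\xi'=au+mv$ runs over the points of a class modulo $|m|$ in a convex set. By \eqref{gprim},
\[|\mathcal K(\xi,\xi')|\leqslant\|g\|_1\|g\|_\square\ll X^{4-3\theta}.\]

Now let $\xi'=\pm\xi$. The matrices corresponding to $(u,v)$ and $(u,v')$ differ by the map $x\mapsto\pm(v-v')\det(\xi,x)/d$. If both lie in $\mathcal H$, then $|v-v'|\leqslant4Bd/X$. Hence
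\[|\mathcal K(\xi,\pm\xi)|\ll\|g\|_2^2\,(Bd/X)^2\leqslant X^{4-2\theta+O(\varepsilon)}.\]

The lattice $\Lambda$ has $O(1+X^2/d)$ primitive vectors with $|\xi|\leqslant X$, and this number is at most $X^{\theta+O(\varepsilon)}$. So the right side of the inequality in \eqref{open} is at most
\[X^{4-2\theta+O(\varepsilon)}\sum_{\xi\in\Lambda}|g(\xi)|^2.\]
A primitive vector $\xi$ lies in exactly one sublattice of $\Z^2$ of index $d$, namely $\Z\xi+d\Z^2$. Summing over $\Lambda$, and then over the at most $X^{2-\theta+O(\varepsilon)}$ values of $d$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{single}]
By Lemmas \ref{flat} and \ref{meansquare} and Cauchy's inequality, the sum \eqref{piece} is at most
\[\big(X^{-4+2\theta}\cdot X^{8-3\theta}\big)^{1/2}X^{O(\varepsilon)}=X^{2-\theta/2+O(\varepsilon)}\]
in absolute value. We sum over the $X^{O(\varepsilon)}$ choices made in Section 6 and add the contribution from Lemma \ref{repeat}. By our choice of $\varepsilon$ and $c$, we obtain $\mathcal M\leqslant X^{2-\varepsilon/3}$. Since $P^k\leqslant X^2$, Lemma \ref{moment} gives
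\[\|\Phi g\|_2\leqslant2^jX^{1-\varepsilon/(6k)}\leqslant2^jP^{-\varepsilon/12}X\leqslant P^{-\varepsilon/20}X.\]
This completes the proof of Proposition \ref{single}, and hence of Proposition \ref{typeII}.
\end{proof}

\section{Proof of Theorem \ref{dense}}

Let $c$ be the constant in Proposition \ref{typeII}, and take $C=5/c$. Put $u=\log(1/\delta)$. Since $\cA_i$ consists of primes, we have $u\geqslant\frac12\log\log N$. We choose
\[j=\lceil u\rceil,\qquad y=u^{2/c},\qquad P=y^{j/3},\qquad X=\sqrt N\,e^{2y^2}.\]
Then $y^2\leqslant(\log N)^{4/5}$, so $X=N^{1/2+o(1)}$. Also $P^c=u^{2j/3}\geqslant e^{10u}\geqslant\log X$. Thus \eqref{param} holds. Families $\cT$ and $\Pi$ exist by the first step in the proof of Proposition \ref{points}, with $L_i=K_i$.

Remove from $\cA_i$ the primes below $\delta N/2$. The remaining primes exceed $N^{9/10}$, and
\[\delta/2\leqslant s_i:=\sum_{p\in\cA_i}\frac1p\leqslant1.\]
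For $p\in\cA_i$ choose a lattice $\Lambda_{i,p}\subset\Z^2$ of index $p$ on which $Q_i\equiv0\pmod p$. Its nonzero vectors have $|Q_i|\geqslant p$, and so have length $\gg\sqrt p$. Hence $\Lambda_{i,p}$ has a basis of vectors of length $\asymp\sqrt p$. For each $i$, a nonzero vector of length at most $N^{3/4}$ lies in at most one of these lattices. Put
\[g=1_{\cR(X)}\sum_{p\in\cA_1}\Big(1_{\Lambda_{1,p}}-\frac1p\Big),\]
and let $h$ be the indicator function of $\bigcup_{p\in\cA_2}\Lambda_{2,p}$. Both functions are bounded by $1$.

Consider the sum of $1_{\Lambda_{1,p}}-1/p$ over a class modulo $q$ in a convex subset of $[-X,X]^2$. If $p\nmid q$, counting lattice points shows that it is $O(X/\sqrt p)$. If $p\mid q$, it has at most one term. Since $\cR(X)$ is a difference of two squares,
\[\|g\|_\square\ll X\sqrt N=X^2e^{-2y^2}.\]

Let $\mathcal N$ be the number of triples $(\pi,\rho,\xi)\in\cT\times\cS\times\cV$ such that $\pi^{-1}\xi\in\cR(X)\cap\Lambda_{1,p_1}$ and $\rho^{-1}\xi\in\Lambda_{2,p_2}$ for some $p_i\in\cA_i$. Proposition \ref{typeII} gives
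\begin{equation}\label{count}
\mathcal N=s_1\sum_{\pi\in\cT}\sum_{\rho\in\cS}\sum_{p\in\cA_2}\big|\cV\cap\pi\cR(X)\cap\Lambda\big|+O\big(|\cS||\cT|X^2P^{-3-c}\big),
\end{equation}
where $\Lambda=\pi\Z^2\cap\rho\Lambda_{2,p}$.

The index $d=p\det\pi\det\rho$ of $\Lambda$ is squarefree, and the nonzero vectors of $\Lambda$ have length $\gg\sqrt p$. The region $\pi\cR(X)$ has area $A=3X^2\det\pi$. By M\"obius inversion, the number of its points which are primitive as vectors of $\Lambda$ is
\[\frac{A}{\zeta(2)d}+O\big(X\sqrt{P/p}\,\log X\big)=(1+o(1))\frac{A}{\zeta(2)d}.\]
If such a point is not in $\cV$, it lies in $q\Z^2$ for a prime $q\mid d$. The case $q=p$ is excluded by size. For the other $q$, the lattice $\Lambda\cap q\Z^2$ has index $q$ in $\Lambda$. These primes remove $O(Aj/(dy))=o(A/d)$ points. Therefore
\[\big|\cV\cap\pi\cR(X)\cap\Lambda\big|\gg\frac Ad\gg\frac{X^2}{2^jP^3p}.\]

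The main term in \eqref{count} is thus $\gg\delta^22^{-j}|\cS||\cT|X^2P^{-3}$. It exceeds the error term, because $\delta^22^{-j}\gg e^{-3u}$ and $P^{-c}\leqslant e^{-10u}$. So $\mathcal N>0$. By \eqref{basic}, any $\xi$ counted by $\mathcal N$ satisfies $p_i\mid Q_i(\xi)$, and
\[\frac{|Q_i(\xi)|}{p_i}\ll\frac{X^2P}{\delta N}\leqslant e^{5y^2}.\]
Since $y^2=u^{4/c}$ and $C=5/c$, this completes the proof of Theorem \ref{dense}. \qed

\end{document}
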